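\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\g}{\mathfrak g}\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{section}

\title{On the singularities of random word maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The singularities of a word map govern the distribution of its values on compact $p$-adic groups. Products of many words in disjoint letters are known to give flat maps whose fibers have rational singularities, but it has not been known whether a typical word does. We show that it does, on any complex semisimple group $G$, provided that the fixed number of letters is large enough in terms of $G$. In particular, representation varieties of random groups with few relators and enough generators have rational singularities. The main tool is a transversality theorem for random products, proved by the polynomial method. It also shows, for any numbers of generators and relators and without the Riemann hypothesis, that these varieties are smooth at every Zariski dense representation.
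\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Word maps}

A word $w$ in the free group $F$ on $r$ letters defines a map $G^r\to G$ for every group $G$. Borel proved in 1983 that this map is dominant if $G$ is a semisimple algebraic group and $w\ne1$ \cite{Bor}. Finer questions about the values of $w$ depend on the singularities of the fibers. Following Aizenbud and Avni \cite{AA}, a morphism of smooth varieties is called \emph{(FRS)} if it is flat and its fibers are reduced with rational singularities. They showed that this is exactly the condition for smooth $p$-adic measures to push forward to measures with continuous density.

In the same paper they proved that a product of sufficiently many commutators is (FRS), and Budur later showed that two suffice for $\SL_N$ \cite{Bud}. For an arbitrary word $w\neq1$, Larsen, Shalev and Tiep obtained flatness for a product of sufficiently many copies of $w$ in disjoint letters \cite{LST}. Glazer and Hendel obtained the (FRS) property for such products \cite{GH1,GH2}. These results concern very special words, and they do not apply to a typical long word in a fixed number of letters.

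\subsection{Random words}

Larsen showed that the generic fiber of almost every word map is geometrically irreducible \cite{Lar}. Special fibers are harder to control. The fiber of $(w_1,\dots,w_s)$ over the identity is the representation scheme $\Hom(\Gamma,G)$ of $\Gamma=F/\langle\!\langle w_1,\dots,w_s\rangle\!\rangle$. Kozma and Lubotzky studied it for random relators whose number grows with their length \cite{KL}. For fixed $s$, work of Becker, Breuillard and Varj\'u, described in \cite[Section 6]{BG}, determines the dimension and the components of its Zariski dense part, assuming the generalized Riemann hypothesis.

This leaves the question of whether a random word is (FRS). A single bad point is enough to destroy the property. Such a point may depend on the whole word, have very large degree over $\Q$, and generate a subgroup which is not Zariski dense.

\subsection{Main results}

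Throughout, $G$ is a connected semisimple group over $\C$, and $w_1,\dots,w_s$ are independent, uniformly random reduced words of length $n$ in $r\ge2$ letters. We fix $G,r,s$ and let $n\to\infty$.

\subsubsection{Rational singularities}

We answer the question as follows in Section \ref{frs}.

\begin{thm}\label{main}
There is an integer $r_0=r_0(G,s)$ such that, if $r\ge r_0$, then
$$(w_1,\dots,w_s):G^r\to G^s$$
is (FRS) with probability $1-O(n^{-c})$ for some $c>0$. One can take $r_0=O(d(s+\log d))$, where $d$ is the largest dimension of a simple factor of $G$.
\end{thm}

We do not know whether $r_0$ can be taken independent of $G$. The theorem has the following consequences, by \cite{Bou}, \cite[Theorem 3.4]{AA} and \cite[Theorem A]{CGH}.

\begin{cor}
Let $G$ be a semisimple Chevalley group scheme and let $r\ge r_0$. The following hold with probability $1-O(n^{-c})$.
\begin{enumerate}
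\item $\Hom(\Gamma,G_\C)$ and $\Hom(\Gamma,G_\C)/\!\!/G_\C$ have rational singularities.
\item For every $p$-adic field $E$ and every compact open subgroup $K\le G(E)$, the image of the Haar measure of $K^r$ has a continuous density on $K^s$.
\item There is a constant $C$, depending on the words, such that for all prime powers $p^k$, every fiber of $G(\Z/p^k)^r\to G(\Z/p^k)^s$ has at most $C|G(\Z/p^k)|^{r-s}$ elements.
\end{enumerate}
\end{cor}

The proof rests on Theorem \ref{trans}, which says that the graph of a random product of polynomial maps misses any given subvariety that a dimension count predicts it should miss. In \cite{KZ,KL}, each step that lowers the dimension of a solution set uses new, independent equations. Here all the equations come from one word. We separate their dependence on the two halves of the word by an interpolation argument, modeled on the degree reduction of Guth and Katz \cite{GK}. The other main input is the uniform spectral gap of Becker and Breuillard \cite{BB}.

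\subsubsection{Zariski dense representations}

At Zariski dense points of the fiber over the identity, no condition on $r$ is needed. We prove the following in Section \ref{dense}.

\begin{thm}\label{smooth}
Let $r\ge2$, $s\ge1$ and $A>0$. With probability $1-O(n^{-A})$, the scheme $\Hom(\Gamma,G)$ is smooth of dimension $(r-s)\dim G$ at every representation with Zariski dense image.
\end{thm}

Thus the dimension formula of Becker, Breuillard and Varj\'u holds unconditionally at every such point. We do not address their statements on nonemptiness and irreducibility.

\subsection{Statement of AI use}
This article was written by an AI system.

\section{Background}

An event is \textbf{negligible} if it has probability $O(n^{-A})$ for every $A$. The words \emph{closed} and \emph{dense} refer to the Zariski topology.

\subsection{Degrees}

The degree of a closed subset $Z$ of affine space is the sum of the degrees of its components. We will use the following forms of B\'ezout's inequality. First, $\deg(Z\cap Z')\le\deg Z\deg Z'$. Second, a subset cut out of $Z$ by polynomials of degree at most $\ell$ has degree at most $\ell^{\dim Z}\deg Z$. The same bound holds for the closure of the image of $Z$ under a polynomial map of degree at most $\ell$.

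Let $h_Z(\ell)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $\ell$. If $Z$ is irreducible of dimension $j$, then
\begin{equation}\label{hilb}
\binom{\ell+j}{j}\le h_Z(\ell)\le\deg Z\binom{\ell+j}{j}.
\end{equation}
The upper bound is from \cite{Cha}. The lower bound holds because some $j$ coordinates are algebraically independent on $Z$.

\subsection{The (FRS) property}

By Elkik's theorem on deformations of rational singularities \cite{Elk}, the locus where a morphism is (FRS) is open, and a point whose tangent cone has rational singularities is a rational singularity.

We also use one direction of \cite[Theorem 3.4]{AA}. Suppose that a morphism of smooth varieties and a point $x$ of its source are defined over a finitely generated field of characteristic zero. Suppose that, over every non-archimedean local field containing this field, some nonnegative Schwartz measure not vanishing at $x$ pushes forward to a measure with continuous density. Then the morphism is (FRS) at $x$.

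\begin{prop}\label{hessian}
Let $f:X\to X'$ be a morphism of smooth varieties which is not (FRS) at $x$. Let $f_1,\dots,f_m$ be its components in any analytic coordinates at $f(x)$. Then some nontrivial linear combination of the $f_i$ has a critical point at $x$ with Hessian of rank at most $2m$.
\end{prop}

\begin{proof}
Suppose not, and let $\kappa$ be the corank of $df_x$. The combinations that are critical at $x$ form a space of dimension $\kappa$. Restrict their Hessians to $\ker df_x$, which has codimension $m-\kappa$. This gives a quadratic map $Q:\ker df_x\to\C^\kappa$ such that $\xi\cdot Q$ has rank at least $2\kappa+1$ for all $\xi\ne0$.

Let $E$ be a non-archimedean local field containing the coefficients of $Q$. Let $\mathcal O$ be its ring of integers, $\psi$ a character of conductor $\mathcal O$, and $B_\xi$ the bilinear form of $\xi\cdot Q$. With $N=\dim\ker df_x$, expanding the square gives
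$$\Big|\int_{\mathcal O^N}\psi(\xi\cdot Q(u))\,du\Big|^2\le\operatorname{vol}\{h\in\mathcal O^N: B_\xi(h,\mathcal O^N)\subseteq\mathcal O\}=O(|\xi|^{-2\kappa-1}).$$
The last estimate holds because the largest minor of size $2\kappa+1$ of $B_\xi$ is bounded below on the compact set $|\xi|=1$. Hence the image of the Haar measure of $\mathcal O^N$ has integrable Fourier transform, and so has continuous density.

It follows that $Q$ is (FRS) at $0$, and by homogeneity along all of $Q^{-1}(0)$. In particular its components form a regular sequence, so $Q^{-1}(0)$ is the tangent cone at $x$ of the fiber of $f$. That fiber therefore has the expected dimension and a rational singularity at $x$. Thus $f$ is (FRS) at $x$, a contradiction.
\end{proof}

\subsection{Review of subgroups of algebraic groups}\label{review}

We identify $G^r$ with $\Hom(F,G)$. A point $x$ has closed conjugation orbit if and only if the closure of $x(F)$ is reductive \cite{Ric}. Up to conjugacy, $G$ has finitely many connected semisimple subgroups, and finitely many homomorphisms from any given finite group. In a connected semisimple group, the tuples of a given length that generate a dense subgroup form an open set (see \cite[Section 4]{BGGT}).

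A closed subgroup $H\le\GL_d(\C)$ equals $H^\circ\Phi$ for a finite group $\Phi$ \cite[Lemme 5.11]{BS}. By Jordan's theorem, $\Phi$ has an abelian normal subgroup $\Phi_0$ of index at most a constant $\mathsf J_d$, and $\log\mathsf J_d=O(d\log d)$ by \cite{Col}. So $H^\circ\Phi_0$ is normal of index at most $\mathsf J_d$ in $H$, with abelian component group. If $H^\circ$ is a torus, then $\Phi_0$ permutes its weights, and we may replace $\Phi_0$ by its subgroup centralizing $H^\circ$. In that case $H$ has a diagonalizable normal subgroup of index at most $d!\,\mathsf J_d$.

The next statement is \cite[Theorem 1.1]{BB}, applied to each orbit of $\langle\Delta\rangle$.

\begin{thm}[Becker--Breuillard]\label{gap}
Let $S$ be connected semisimple. There is $\eps_S>0$ with the following property. If a finite set $\Delta\subseteq S$ generates a dense subgroup, and $L<S$ is a proper closed subgroup, then
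$$\sum_{\delta\in\Delta}\|\delta f-f\|^2\ge\eps_S\|f\|^2\qquad\text{for all }f\in\ell^2(S/L).$$
\end{thm}

\subsection{Switches in random words}

Let $a_1,\dots,a_r$ be the letters. The following construction confines the randomness of a word to a prescribed normal subgroup.

\begin{cons}\label{switch}
Fix a normal subgroup $\cN\le F$, a finite nonempty set $\Sigma\subseteq\cN\setminus\{1\}$, and an integer $T$. For $m$ large, none of the reduced words $\tilde\sigma=a_2^m\sigma a_2^{-m}$ with $\sigma\in\Sigma$ begins or ends with $a_1^{\pm1}$. Let $\Omega$ be the set of words
$$a_1\tilde\sigma_1^{\pm1}a_1\tilde\sigma_2^{\pm1}\cdots a_1\tilde\sigma_{|\Sigma|}^{\pm1}a_1,$$
taken over all orderings of $\Sigma$ and all signs. These words are reduced, have a common length, and are congruent modulo $\cN$. Put $g_0=a_1a_2^m$. Changing the first sign shows that each $g_0\sigma^2g_0^{-1}$ equals $\omega\omega'^{-1}$ for some $\omega,\omega'\in\Omega$.

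Cut a random reduced word $w$ of length $n$ into consecutive blocks of that common length, and call a block a \textbf{switch} if it lies in $\Omega$. The \textbf{skeleton} of $w$ consists of the positions of the switches and the letters outside them. All words in $\Omega$ begin and end with $a_1$, so given the skeleton, the switches are independent and uniform in $\Omega$.

Write $w=v_0\omega_1v_1\omega_2v_2\cdots$, where the $\omega_i$ are the switches. Fix $\omega_*\in\Omega$, and put $p_i=v_0\omega_*v_1\cdots\omega_*v_{i-1}$. The \textbf{steps}
$$\theta_i=p_i\omega_i\omega_*^{-1}p_i^{-1}\in\cN$$
are independent given the skeleton. With $g_i=p_ig_0$, we have:
\begin{equation}\label{quot}
\text{for each $\sigma\in\Sigma$, two values $\theta,\theta'$ of $\theta_i$ satisfy }\theta\theta'^{-1}=g_i\sigma^2g_i^{-1}.
\end{equation}
Divide the $n$ positions into $T$ consecutive \textbf{segments} of nearly equal length. Let $\Theta_t$ be the product of the steps whose switches begin in the $t$th segment. Then
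$$w=\Theta_1\cdots\Theta_Tv,$$
where $v$ depends only on the skeleton, and every factor has length at most $2n$.

Each block is a switch with probability bounded below, conditionally on all earlier blocks other than its predecessor. So outside a negligible set of skeletons, every run of $n^{1/10}$ letters contains a switch. We always discard this negligible set. Each segment then has at least $n^{4/5}$ steps.
\end{cons}

\section{Anti-concentration}

\begin{defn}
A random element $\gamma$ of a connected algebraic group $N$ is \textbf{$\delta$-diffuse} if $\PP(\gamma\in gL)\le\delta$ for all $g\in N$ and all proper closed subgroups $L<N$.
\end{defn}

This property is preserved by multiplication on either side by an independent random element. In this section we show that it controls all subvarieties, and we then establish it in the two situations we need.

\subsection{Subvarieties}

For semisimple groups, a bound of the following kind is \cite[Theorem 1.3]{BB}.

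\begin{lem}\label{subvar}
Let $N\le\SL_k$ be closed and connected, and let $V\subseteq N$ be closed of dimension at most $j<\dim N$. A product of more than $j$ independent $\delta$-diffuse elements lies in $V$ with probability at most $2\delta^{2^{-j}}\deg V$.
\end{lem}

\begin{proof}
We may assume that $\delta\le1$ and that $V$ is irreducible. The case $j=0$ is immediate. Write the product as $\gamma\gamma'$, with $\gamma$ the first factor, and let $\tilde\gamma$ be an independent copy of $\gamma$. By Cauchy--Schwarz,
$$\PP(\gamma\gamma'\in V)^2\le\PP(\gamma'\in\gamma^{-1}V\cap\tilde\gamma^{-1}V).$$
The two translates coincide with probability at most $\delta$, since the stabilizer of $V$ is a proper closed subgroup. Otherwise their intersection has dimension less than $j$ and degree at most $(\deg V)^2$. By induction the right side is at most $\delta+2\delta^{2^{1-j}}(\deg V)^2$, which proves the bound.
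\end{proof}

\subsection{Perfect groups}

Let $N=U\rtimes S$, where $S$ is connected semisimple, $U$ is unipotent, and $U^{\rm ab}$ has no nonzero $S$-fixed vector. Then $N$ is perfect. It acts transitively by affine maps on every quotient $S$-module $E$ of $U^{\rm ab}$.

\begin{lem}\label{levi}
A proper closed subgroup $L<N$ which surjects onto $S$ fixes a point of some irreducible quotient $E$ of $U^{\rm ab}$.
\end{lem}

\begin{proof}
Since $U$ is nilpotent, $L\cap U$ has proper image in $U^{\rm ab}$. This image is $S$-stable, so it vanishes in some irreducible quotient $E$. The image of $L$ in $E\rtimes S$ is then the graph of an algebraic cocycle. This cocycle is a coboundary because $S$ is reductive.
\end{proof}

\begin{lem}\label{perfect}
Let $\theta_1,\dots,\theta_m\in N$ be independent. Suppose each is uniform on a multiset of size $q$ whose quotients $\theta\theta'^{-1}$ generate a dense subgroup. Then $\theta_1\cdots\theta_m$ is $(1-c)^m$-diffuse, where $c>0$ depends only on $S$ and $q$.
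\end{lem}

\begin{proof}
Let $L<N$ be proper and closed, and let $\Delta$ be the set of quotients for one $\theta_i$. We claim that every unit vector in $\ell^2(N/L)$ is moved by at least $\eps=\eps(S,q)>0$ by some element of $\Delta$. Expanding $\|\mathbb E\,\theta_i^{-1}f\|^2$ then shows that the averaging operator of $\theta_i$ has norm at most $1-c$, which proves the lemma.

To prove the claim we may replace $N/L$ by an equivariant quotient, by taking $\ell^2$ norms on the fibers. If $L$ does not surject onto $S$, the claim follows from Theorem \ref{gap}. Otherwise Lemma \ref{levi} reduces us to $\ell^2(E)$, where we argue as in Lindenstrauss--Varj\'u \cite{LV}.

Suppose every $\delta\in\Delta$ moves the unit vector $f\in\ell^2(E)$ by less than $\eps$. Then it moves the probability measure $|f|^2$ by less than $2\eps$ in $\ell^1$. Let $\mu$ be the law of the difference of two independent samples from $|f|^2$. The linear part of $\delta$ moves $\mu$ by less than $4\eps$. Apply Theorem \ref{gap} to $\sqrt\mu$ on the $S$-orbits in $E\setminus\{0\}$ to get
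$$\eps_S(1-\mu(0))\le4\eps q^2.$$
For small $\eps$ this gives $\mu(0)\ge3/4$. So $|f|^2$ has an atom of mass at least $3/4$, which must be fixed by $\Delta$. By density it is fixed by $N$, contradicting transitivity.
\end{proof}

\subsection{The additive group}

We first recall a form of Hal\'asz's inequality \cite{Hal}, with the proof by H\"older's inequality from \cite{FJZ}.

\begin{lem}\label{halasz}
Let $X_1,\dots,X_m\in\C$ be independent. Suppose each is uniform on a multiset of size $q$ having $\rho$ differences that are linearly independent over $\Q$. Then $\sum X_i$ takes any given value with probability $O_{q,\rho}(m^{-\rho/2})$.
\end{lem}

\begin{proof}
Apply a homomorphism to $\Z^\rho$, defined on the group generated by all the values, which keeps each chosen tuple $d_{i1},\dots,d_{i\rho}$ of differences independent. The characteristic functions on $(\mathbb R/\Z)^\rho$ then satisfy
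$$|\phi_i(t)|^2\le\exp\Big(-q^{-2}\sum_j(1-\cos2\pi\langle d_{ij},t\rangle)\Big).$$
The map $t\mapsto(\langle d_{ij},t\rangle)_j$ preserves Haar measure, so $\int|\phi_i|^m=O(m^{-\rho/2})$. The probability is at most $\int\prod_i|\phi_i|\le\prod_i(\int|\phi_i|^m)^{1/m}$.
\end{proof}

Now fix a normal subgroup $F_1\le F$ of finite index, a transversal for it, and a basis of the lattice $\Lambda=F_1/F_1'$. For $g\in F$, write $g=zq$ with $z\in F_1$ and $q$ in the transversal, and let $[g]\in\Lambda$ be the class of $z$.

\begin{lem}\label{spread}
Outside a negligible event, the following holds for every segment and every real linear form $\psi$ of norm one on $\Lambda$. The numbers $\psi([g])$, for prefixes $g$ of $w$ ending in the segment, form a set of diameter at least $n^{3/10}$.
\end{lem}

\begin{proof}
By passing to a $1/n$-net, it suffices to obtain diameter $2n^{3/10}$ for a fixed $\psi$. The segment contains at least $n^{1/10}$ disjoint pieces of length $\lfloor n^{4/5}\rfloor$. Given the preceding letters, a piece is a random reduced word conditioned on an event of probability at least $1/2$.

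Apply Construction \ref{switch} to such a word, with $\cN=F_1$ and with $\Sigma$ representing the basis of $\Lambda$. Outside a negligible event it has at least $n^{7/10}$ switches. Given its skeleton, the increment of $\psi([g])$ across the piece is a constant plus a sum of independent terms, one for each switch. Conjugation acts on $\Lambda$ through a finite group, so by \eqref{quot} each term has two values whose distance is bounded below. By the Kolmogorov--Rogozin inequality \cite{Rog}, a sum of $m$ such terms lies in a given interval of length $l\ge1$ with probability $O(l/\sqrt m)$.

So for large $n$, the increment exceeds $2n^{3/10}$ in absolute value with conditional probability at least $1/2$. The probability that this fails for every piece is negligible.
\end{proof}

For $K\ge2$, let $m_K$ be the least common multiple of the orders of the roots of unity of degree less than $2K$ over $\Q$.

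\begin{prop}\label{additive}
Apply Construction \ref{switch} with $\cN=F_1'$. Outside a negligible set of skeletons, the following holds.

Let $f=\chi\ell$, where $\chi:\Lambda\to\C^\times$ is a character of order greater than $m_K$ (possibly infinite), and $\ell:\Lambda\to\C$ is a nonzero affine function. For the steps of one segment, let $X_i\in\C$ be a function of $\theta_i$. Suppose that $f([g_i]+u)$ is a difference of two values of $X_i$ whenever $\|u\|_1\le K$. Then $\sum X_i$ takes any given value with conditional probability $O(n^{-2(K-1)/5})$, uniformly in $f$ and the $X_i$.
\end{prop}

\begin{proof}
Suppose first that $\zeta=\chi(u_1)$ is transcendental or of degree at least $2K$, for some basis vector $u_1$. For each $i$, choose $u_0$, equal to zero or a basis vector, with $\ell([g_i]+u_0)\ne0$. The values $f([g_i]+u_0+ju_1)$ for $0\le j<K$ have the form $\zeta^j(c_0+c_1j)$ with $c_0\ne0$.

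A rational relation among these values is a polynomial $P\in\Q[X]$ of degree less than $K$ with $c_0P(\zeta)+c_1\zeta P'(\zeta)=0$. The Wronskian of two such polynomials vanishes at $\zeta$ and has degree less than $2K$. It is therefore zero, and the two polynomials are proportional. So Lemma \ref{halasz} applies with $\rho=K-1$.

Otherwise, by the definition of $m_K$, some basis vector has a value $\zeta$ of degree less than $2K$ which is not a root of unity. By the theorems of Kronecker and Northcott, there is an absolute value on $\C$, extending a standard one on $\Q$, with $\log|\zeta|\ge c(K)>0$. Thus $\log|\chi|$ is a linear form of norm at least $c(K)$.

Let $\|\ell\|$ be the largest absolute value of a coefficient of $\ell$. Since $[g_i]=O(n)$, the maximum of $|\ell([g_i]+u_0)|$ over the above choices of $u_0$ is within a factor $O(n)$ of $\|\ell\|$. Hence $X_i$ has a difference $d_i$ with
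$$\log|d_i|=\log|\chi([g_i])|+\log\|\ell\|+O(\log n).$$
The class $[g_i]$ is within $O(1)$ of the class of the prefix preceding the $i$th switch, and successive switches are $O(n^{1/10})$ letters apart. By Lemma \ref{spread}, we can therefore select at least $n^{1/10}$ indices for which the numbers $\log|\chi([g_i])|$ are pairwise at least $c(K)n^{3/20}$ apart. For large $n$, the corresponding $d_i$ have distinct subset sums.

For each selected $i$, choose a pair in $\Omega$ which gives the difference $d_i$. Condition on which of the selected switches fall in their pairs, and on the values of all the remaining switches. If $j$ of them fall in their pairs, then any value of the sum has probability at most $2^{-j}$. Averaging gives the negligible bound $(1-1/|\Omega|)^{n^{1/10}}$.
\end{proof}

\section{A transversality theorem}

In this section we prove the following result. All random maps take finitely many values.

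\begin{thm}\label{trans}
Let $M,k,A$ be positive integers and put $T=k^4$. There is an integer $B$ such that the following holds for all $n\ge2$.

Let $Y\subseteq\C^M$ be locally closed. For $y\in Y$, let $N_y\le\SL_k$ be a closed connected subgroup of degree at most $n^A$, whose dimension $\nu$ is independent of $y$. Let $\gamma_1,\dots,\gamma_T:\C^M\to\Mat_k$ be independent random polynomial maps of degree at most $n^A$. Assume that $\gamma_t(y)$ is an $n^{-B}$-diffuse element of $N_y$ for all $t$ and all $y\in Y$.

If $Z\subseteq\overline Y\times\Mat_k$ is closed, with $\dim Z<\nu$ and $\deg Z\le n^A$, then
$$\PP\big((y,\gamma_1(y)\cdots\gamma_T(y))\in Z\text{ for some }y\in Y\big)\le n^{-A}.$$
\end{thm}

\begin{proof}
Group the factors into $k^2$ products of $k^2$ factors each, and apply Lemma \ref{subvar}. After changing $A$ and $B$, we may replace the diffuseness hypothesis by
\begin{equation}\label{hyp}
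\PP\big(f(\gamma_t(y))=0\big)\le n^{-B}\deg f
\end{equation}
for all $y\in Y$ and all polynomials $f$ that do not vanish identically on $N_y$.

We show by induction on $j<\nu$ that for every $A$ some $B$ suffices, whenever $\dim Z\le j$ and the number of factors is between $j+1$ and $k^2$. The case $j=-1$ is trivial. For the inductive step, it suffices to prove the bound $n^{-2A}$ when $Z$ is irreducible of dimension $j$ and meets $Y\times\Mat_k$. Below, $C,C',C''$ and the exponents $O(1)$ depend only on $M,k,A$.

Write the product as $\gamma\gamma'$, with $\gamma$ the first factor. Call a pair $(\gamma,\gamma')$ \emph{bad} if the event occurs. For each bad pair choose a witness $y$, and put
$$P(\gamma,\gamma')=(y,\ \gamma(y)\gamma'(y),\ \gamma(y)).$$
This point lies on both of the sets
$$D_\gamma=\{(y,z,\gamma(y)):(y,z)\in Z\},\qquad D'_{\gamma'}=\{(y,z,z\gamma'(y)^{-1}):(y,z)\in Z\}.$$
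Inverses are given by adjugates, so each set is the image of $Z$ under a polynomial map of degree $n^{O(1)}$. By \eqref{hilb}, the polynomials of degree at most $\ell$ restrict on each set to a space of dimension at most $h=n^C\ell^j$, for a suitable integer $C$.

On the other hand, the closure of
$$D=\{(y,z,g):(y,z)\in Z,\ y\in Y,\ g\in N_y\}$$
has dimension at least $j+\nu$, since it has fibers of dimension at least $\nu$ over a dense open subset of $Z$. Put $m=3n^{2A}h$. Then $mh\le n^{C'}\ell^{2j}$. Because $2j<j+\nu$, we can choose $\ell=n^{C''}$ so that
\begin{equation}\label{count}
mh<\binom{\ell+j+\nu}{j+\nu}.
\end{equation}

Take copies $\gamma^{(1)},\dots,\gamma^{(m)}$ of $\gamma^{(0)}=\gamma$, independent of one another and of $\gamma,\gamma'$. By \eqref{count} and \eqref{hilb}, there is a polynomial $f$ of degree at most $\ell$ which vanishes on $D_{\gamma^{(1)}},\dots,D_{\gamma^{(m)}}$ but not on $D$. Choose $f$ and a point $(y_0,z_0,g)\in D$ where $f\ne0$, both depending only on these $m$ copies. There are two exceptional events.

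\emph{The pair $(\gamma,\gamma')$ is bad and $f(P(\gamma,\gamma'))\ne0$.} Consider the points $P(\gamma^{(i)},\gamma')$, for those $0\le i\le m$ for which they are defined. They all lie on $D'_{\gamma'}$, so their evaluation functionals on polynomials of degree at most $\ell$ span a space of dimension at most $h$. Thus at most $h$ indices have a functional outside the span of the others. On the present event, $0$ is such an index. By symmetry, the event has probability at most $h/(m+1)\le n^{-2A}/3$.

\emph{We have $f(y_0,z_0,\gamma(y_0))=0$.} By \eqref{hyp} this has probability at most $\ell n^{-B}$, which is at most $n^{-2A}/3$ for large $B$.

Outside the second event, the set
$$Z'=\{(y,\gamma(y)^{-1}z):(y,z)\in Z,\ f(y,z,\gamma(y))=0\}$$
is closed in $\overline Y\times\Mat_k$, of dimension less than $j$ and degree $n^{O(1)}$. It is independent of $\gamma'$. Outside the first event, the witness of a bad pair satisfies $(y,\gamma'(y))\in Z'$. By induction this has probability at most $n^{-2A}/3$ for large $B$. Adding the three bounds completes the proof.
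\end{proof}

\section{On the (FRS) property of random words}\label{frs}

In this section we prove Theorem \ref{main}. Isogenies are \'etale and products of (FRS) maps are (FRS), so we may assume that $G\le\SL(\g)$ is simple and adjoint, of dimension $d$. Put
$$t_0=\lceil\log_2(d!\,\mathsf J_d)\rceil+d+2,\qquad b=\lfloor(r-t_0)/2\rfloor.$$
We assume that
\begin{equation}\label{r0}
b>2sd\qquad\text{and}\qquad(b-2sd)^2>(r+s+2)d.
\end{equation}
This holds for all $r\ge r_0$, for some $r_0=O(d(s+\log d))$.

The locus where the word map is not (FRS) is closed and invariant under conjugation. If it is nonempty, it contains a closed orbit. So it suffices to rule out points $x$ of this locus for which the closure $H$ of $x(F)$ is reductive. We call such points \textbf{singular}, and we treat them in three cases according to the structure of $H$.

\subsection{Generalities on second derivatives}

Fix a free basis $e_1,\dots,e_r$ of $F$ and disjoint sets $I,J$ of $b$ indices each. Let
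$$R=\C[\eps_i,\eta_j:i\in I,\ j\in J]\big/\big((\eps_i)_{i\in I}^2+(\eta_j)_{j\in J}^2\big).$$
We view $G(R)$ as a subgroup of $\SL_k(\C)$ with $k=d(b+1)^2$. Each $g\in G(R)$ can be written uniquely as
$$g=\exp\Big(\sum\eps_iA_i(g)+\sum\eta_jB_j(g)+\sum\eps_i\eta_jC_{ij}(g)\Big)\bar g,$$
with $\bar g\in G$ and coefficients in $\g$.

A \textbf{parameter} is a tuple $y=(x,\alpha,\beta,\xi)\in G^r\times\g\times\g\times(\g^*)^s$. The parameters form a variety of dimension $(r+s+2)d$ in $\C^M$, where $M=rd^2+(s+2)d$. Define $\lambda_y:F\to G(R)$ by
$$e_i\mapsto\exp(\eps_i\alpha)x(e_i)\quad(i\in I),\qquad e_j\mapsto\exp(\eta_j\beta)x(e_j)\quad(j\in J),$$
and by $\lambda_y=x$ on the other basis elements. Call $y$ \textbf{degenerate} if the $b\times b$ matrix
\begin{equation}\label{matrix}
\Big(\sum_{t=1}^s\xi_t\big(C_{ij}(\lambda_y(w_t))\big)\Big)_{i\in I,\,j\in J}
\end{equation}
has rank at most $2sd$.

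Suppose $x$ is singular. By Proposition \ref{hessian}, there is $\xi\ne0$ such that the function
$$x'\mapsto\sum_t\xi_t\big(\log(x'(w_t)x(w_t)^{-1})\big)$$
is critical at $x$, with Hessian of rank at most $2sd$. The matrix \eqref{matrix} is this Hessian evaluated on two families of tangent vectors. Hence $(x,\alpha,\beta,\xi)$ is degenerate for \emph{every} choice of the basis and of $I,J,\alpha,\beta$. By symmetry among the words, we need only treat the case $\xi_1\ne0$.

Let $V_y$ and $V'_y$ be the spans of $x(F)\alpha$ and $x(F)\beta$, and let $W_y=[V_y,V'_y]$. Put
$$U_y=\exp\Big(\sum\eps_iV_y+\sum\eta_jV'_y+\sum\eps_i\eta_jW_y\Big).$$
This is a unipotent group normalized by $x(F)$, and $\lambda_y(F)\subseteq U_y\,x(F)$. We have $[U_y,U_y]=\exp(\sum\eps_i\eta_jW_y)$ and $U_y^{\rm ab}=V_y^{b}\oplus(V'_y)^{b}$.

Words of length at most $d$ suffice to span $V_y$ and $V'_y$. So any constructible set of parameters is a finite union of locally closed \textbf{strata} on which $V_y,V'_y,W_y$ form vector bundles.

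From now on, $T$ and $B$ are the integers given by Theorem \ref{trans} for $M$, $k$ and $A=M+k^2+1$. They depend only on $G,r,s$.

\begin{prop}\label{reduction}
Fix the basis, the sets $I,J$, and a stratum $Y$ on which $\xi_1([\alpha,\beta])\ne0$. Apply Construction \ref{switch} to $w_1$ with fixed $\cN$ and $\Sigma$. Let $N_y\le G(R)$ be connected subgroups of constant dimension $\nu$, which form a fixed closed subset of $Y\times\Mat_k$ and contain $\lambda_y(\cN)$ and $[U_y,U_y]$.

Suppose that, outside a negligible set of skeletons, every $\lambda_y(\Theta_t)$ is $n^{-B}$-diffuse in $N_y$ for every $y\in Y$. Then $Y$ contains a degenerate parameter with probability $O(1/n)$.
\end{prop}

\begin{proof}
Condition on the skeleton and on $w_2,\dots,w_s$. Let $Z$ be the closure of the set of $(y,z)$, with $y\in Y$ and $z\in N_y$, such that \eqref{matrix} has rank at most $2sd$ when $\lambda_y(w_1)$ is replaced by $z\lambda_y(v)$. The relevant minors have degree $O(n)$, so $\deg Z\le n^A$ for large $n$.

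Multiplying $z$ on the left by $\exp(\sum\eps_i\eta_jD_{ij})$, with $D_{ij}\in W_y$, adds $(\xi_1(D_{ij}))$ to the matrix. This is an arbitrary $b\times b$ matrix, because $\xi_1$ is nonzero on $W_y$. The rank condition therefore has codimension $(b-2sd)^2$ in $N_y$. By \eqref{r0}, $\dim Z<\nu$. Now apply Theorem \ref{trans} to the maps $\gamma_t(y)=\lambda_y(\Theta_t)$, which have degree $O(n)$.
\end{proof}

\subsection{The nonabelian case}

\begin{claim}\label{nonab}
The probability that there is a singular point with $H^\circ$ nonabelian is $O(1/n)$.
\end{claim}

\begin{proof}
Let $x$ be such a point. After conjugating, $S=[H^\circ,H^\circ]$ belongs to a fixed finite list. Write $\g=\g^S\oplus\g_1$ as an $S$-module. Since $[\g^S,\g_1]\subseteq\g_1$, the space $\g_1+[\g_1,\g_1]$ is a nonzero ideal, and so equals $\g$. Also $\g_1=[\operatorname{Lie}S,\g_1]\subseteq[\g_1,\g_1]$. Hence we can choose $\alpha,\beta\in\g_1$ with $\xi_1([\alpha,\beta])\ne0$. Use the basis $e_i=a_i$. Some set $I_0$ of at most $d$ basis elements has no common nonzero fixed vector in $\g_1$. Choose $I,J$ disjoint from $I_0$.

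We claim that the closure of $\lambda_y(F)$ is $U_y\rtimes H$. If not, the proof of Lemma \ref{levi}, applied to the reductive group $H$, gives an irreducible quotient $H$-module $E$ of $U_y^{\rm ab}$ in which $\lambda_y(F)$ fixes a point. The module $E$ embeds in $\g_1$, and the basis elements in $I_0$ act linearly, so the fixed point is $0$. Then all the $\eps_i\alpha$ and $\eta_j\beta$ map to zero in $E$. This is impossible, since they generate $U_y^{\rm ab}$ as an $H$-module.

Let $F_1$ be the preimage under $x$ of the group $H^\circ\Phi_0$ from Subsection \ref{review}. It has bounded index, so it too belongs to a fixed finite list. Put $\cN=F_1''$. The second derived group of $H^\circ\Phi_0$ is $S$, and $U_y\rtimes S$ is perfect. So $\lambda_y(\cN)$ is dense in $N_y=U_y\rtimes S$.

It remains to find one set $\Sigma$ that works for all these parameters. Fix $S,F_1,I,J$. Consider the constructible set of parameters satisfying the following conditions: $x(F)$ normalizes $S$; $x(\cN)\subseteq S$; $V_y$ and $V'_y$ are $S$-submodules of $\g_1$; and $\xi_1([\alpha,\beta])\ne0$. Fix one of its strata. On it, $N_y=U_y\rtimes S$ contains $\lambda_y(\cN)$ and is normalized by $\lambda_y(F)$. For finite $\Sigma\subseteq\cN\setminus\{1\}$, let $Y_\Sigma$ be the subset of the stratum where the elements $\lambda_y(\sigma^2)$ generate a dense subgroup of $N_y$.

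The set $Y_\Sigma$ is open. Indeed, density of the image in $S$ is an open condition. Where it holds, Lemma \ref{levi} shows that density in $N_y$ fails exactly when there is a nonzero pair $(\pi,u)\in\Hom_S(U_y^{\rm ab},\g_1)\oplus\g_1$ with
$$\pi\big(\lambda_y(\sigma^2)x(\sigma^2)^{-1}\big)=u-x(\sigma^2)u\qquad\text{for all }\sigma\in\Sigma.$$
The existence of a nonzero solution of this linear system is a closed condition.

If $\lambda_y(\cN)$ is dense in $N_y$, then $y\in Y_\Sigma$ for some $\Sigma$. To see this, note that the squares generate a dense subgroup because $N_y$ is connected. Choose finitely many of them generating a subgroup whose closure has maximal dimension. The identity component $N^*$ of this closure is normal, and $N_y/N^*$ has a dense locally finite subgroup. By the Jordan--Schur theorem, $N_y/N^*$ is abelian. As it is also perfect, it is trivial.

By the Noetherian property, one set $Y=Y_\Sigma$ contains all the others. For $y\in Y$, \eqref{quot} and Lemma \ref{perfect} show that each $\lambda_y(\Theta_t)$ is $(1-c)^{n^{4/5}}$-diffuse, with $c$ independent of $y$. Proposition \ref{reduction}, applied to these finitely many sets $Y$, proves the claim.
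\end{proof}

\subsection{The virtually abelian case}

Suppose now that $H^\circ$ is a torus, possibly trivial. Put $K=3B+2$. We first attach to $x$ a subgroup of $F$ and a basis.

By Subsection \ref{review}, a normal subgroup $F_0\le F$ of index at most $d!\,\mathsf J_d$ acts diagonalizably on $\g$. Replace it by the common kernel of its weights of order at most $m_K$, and repeat until nothing changes. Each nontrivial weight killed in this way enlarges the fixed space. We arrive at a normal subgroup $F_1\le F$ such that every nontrivial weight of $F_1$ on $\g$ has order greater than $m_K$. The group $F_0/F_1$ is abelian of order at most $m_K^d$, and it is generated by $d$ elements. In particular, $F_1$ belongs to a fixed finite list.

For each such $F_1$, fix a basis $e_1,\dots,e_r$ and a set $I_0$ of at most $t_0-2$ indices such that $e_i\in F_1$ for $i\notin I_0$. To construct these, first choose at most $\log_2[F:F_0]$ letters that generate $F/F_0$. Multiply the other letters by words in these, so that they lie in $F_0$. Then use Smith normal form to move all but $d$ of them into $F_1$.

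Fix also a transversal for $F_1$ inside $\langle e_i:i\in I_0\rangle$. The group $F_1$ is generated by its intersection with this subgroup and by the elements $qe_iq^{-1}$, with $q$ in the transversal and $i\notin I_0$. So we can fix a finite generating set of $F_1$, each of whose members involves at most one $e_i$ with $i\notin I_0$.

\begin{claim}\label{ab}
The probability that there is a singular point with $H^\circ$ a torus and $x(F_1)\ne1$ is $O(1/n)$.
\end{claim}

\begin{proof}
Let $\g_1\ne0$ be the sum of the nontrivial weight spaces of $F_1$. As before, $\g_1+[\g_1,\g_1]=\g$. If $\xi_1$ vanished on $[\g_1,\g]$, its coadjoint stabilizer would contain $\g_1$ and hence all of $\g$, forcing $\xi_1=0$. So there are weight vectors $\alpha,\beta$, with weights $\chi\ne1$ and $\chi'$, such that $\xi_1([\alpha,\beta])\ne0$.

Choose a generator $h$ of $F_1$ with $\chi(h)\ne1$. If $\chi'\ne1$, choose also a generator $h'$ with $\chi'(h')\ne1$. Take $I,J$ disjoint from $I_0$ and from the indices occurring in $h,h'$.

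There are finitely many possibilities for $F_1,h,h',I,J$ and for whether $\chi'$ is trivial. Fix one of them. Let $Y$ be a stratum of the constructible set of parameters satisfying the following conditions:
\begin{itemize}
\item $x(F_1')=1$ and $\xi_1([\alpha,\beta])\ne0$;
\item $\alpha$ is a weight vector whose weight $\chi$ has order greater than $m_K$, with $\chi(h)\ne1$;
\item $\beta$ is a weight vector whose weight $\chi'$ is, according to the case, either trivial or of order greater than $m_K$ with $\chi'(h')\ne1$.
\end{itemize}

Put $\cN=F_1'$. If $\chi'\ne1$, let $N_y=U_y$. If $\chi'=1$, let
$$N_y=\exp\Big(\sum\eps_iV_y+\sum\eps_i\eta_jW_y\Big).$$
In the second case $F_1$ acts trivially on $V'_y$, so each $B_j\circ\lambda_y$ is a homomorphism on $F_1$ and vanishes on $\cN$. Thus $\lambda_y(\cN)\subseteq N_y$ in both cases.

For $i\in I$, let $\sigma_i=he_ih^{-1}e_i^{-1}\in\cN$. Then
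$$\lambda_y(\sigma_i)=\exp\big(\eps_i(\chi(h)-1)\alpha\big).$$
If $\chi'\ne1$, define $\sigma_j$ for $j\in J$ in the same way using $h'$. Let $\Sigma$ consist of the conjugates of these elements by all $q'^{-1}uq$. Here $q,q'$ run over the transversal, and $u\in F_1$ runs over representatives of the vectors in $\Lambda=F_1/F_1'$ of $\ell^1$ norm at most $K$.

We now verify diffuseness. Since $N_y$ is unipotent, any proper closed subgroup lies in the kernel of a nonzero algebraic homomorphism $\phi:N_y\to\C$. We also view $\phi$ as a linear form on the Lie algebra. For $i\in I$ and $q$ in the transversal, put $\alpha_q=2(\chi(h)-1)x(q)\alpha$. These vectors span $V_y$. For $z\in F_1$, we compute
\begin{align*}
f(z)&:=\phi\big(\lambda_y(zq\sigma_i^2q^{-1}z^{-1})\big)\\
&=\chi(q^{-1}zq)\Big(\phi(\eps_i\alpha_q)+\sum_{j\in J}\phi\big(\eps_i\eta_j[B_j(\lambda_y(z)),\alpha_q]\big)\Big).
\end{align*}
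We show that $i$ and $q$ can be chosen so that the second factor is a nonzero affine function on $\Lambda$.

If $\chi'\ne1$, the sum over $j$ vanishes, because $\phi$ kills commutators. After exchanging the roles of $I$ and $J$ if necessary, some $\phi(\eps_i\alpha_q)$ is nonzero.

If $\chi'=1$, the sum is additive in $z$. At $z=q'e_jq'^{-1}$ it equals $\phi(\eps_i\eta_j[x(q')\beta,\alpha_q])$. The vectors $\eps_i\eta_j[x(q')\beta,\alpha_q]$ and $\eps_i\alpha_q$ span the Lie algebra of $N_y$, so again some choice of $i$ and $q$ works.

Write $g_i=z_iq_i$ with $z_i\in F_1$ and $q_i$ in the transversal, where $i$ now indexes the steps. Since $g_i\cdot q_i^{-1}uq=z_iuq$, \eqref{quot} shows that $f([g_i]+u)$ is a difference of two values of $\phi(\lambda_y(\theta_i))$ whenever $\|u\|_1\le K$. By Proposition \ref{additive}, each $\lambda_y(\Theta_t)$ is $O(n^{-2(K-1)/5})$-diffuse, uniformly in $y$. This bound is at most $n^{-B}$ for large $n$, so Proposition \ref{reduction} proves the claim.
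\end{proof}

\subsection{The finite case}

\begin{claim}\label{fin}
The probability that there is a singular point with $H^\circ$ a torus and $x(F_1)=1$ is $O(n^{-c})$.
\end{claim}

\begin{proof}
There are finitely many such $x$ up to conjugacy, so we may fix one. We show that the word map is a submersion at $x$ with probability $1-O(n^{-c})$. Renumber the basis so that $e_1,\dots,e_s\in F_1$. Let $D_u(w)$ be the Fox derivative of $w$ with respect to $e_u$, evaluated in the span $\mathcal A\subseteq\operatorname{End}(\g)$ of $x(F)$. It suffices to show that the block matrix $(D_u(w_t))_{t,u\le s}$ is invertible.

Suppose that its first $t-1$ block rows and columns form an invertible matrix, and condition on $w_1,\dots,w_{t-1}$. Apply Construction \ref{switch} to $w_t$, with $\cN$ the normal closure of $e_t$, and with $\Sigma$ the set of conjugates of $e_t$ by the transversal. Each $D_u$ is a homomorphism on $\cN$. It vanishes there for $u\ne t$, while $D_t(ge_tg^{-1})=x(g)$.

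Given the skeleton, the next leading block minor is therefore a nonzero multiple of $\det(X+X_0)$, where $X_0$ is fixed and $X=\sum_jD_t(\Theta_j)\in\mathcal A$. This polynomial in $X$ is nonzero on $\mathcal A$, since $\mathcal A$ contains the scalars. By \eqref{quot}, the differences of the values of each $D_t(\theta_i)$ span $\mathcal A$. Lemma \ref{halasz} with $\rho=1$ shows that each $D_t(\Theta_j)$ is $O(n^{-2/5})$-diffuse in the additive group $\mathcal A$. By Lemma \ref{subvar}, the minor vanishes with probability $O(n^{-c})$. Induction on $t$ proves the claim.
\end{proof}

Claims \ref{nonab}, \ref{ab} and \ref{fin} cover all singular points. This completes the proof of Theorem \ref{main}.

\section{Zariski dense representations}\label{dense}

We now allow any $r\ge2$ and $s\ge1$.

\begin{proof}[Proof of Theorem \ref{smooth}]
It suffices to show that the word map is a submersion at every dense $x$ with $x(w_1)=\dots=x(w_s)=1$. This can be checked on each simple adjoint quotient, so assume that $G$ is simple and adjoint of dimension $d$. Put $m=(r-1)d$.

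The group $G$ acts freely on the open set of dense representations. By Noetherian induction, taking transversals to the orbits, we find finitely many locally closed subsets $Y$ of this set, of dimension at most $m$, which together meet every orbit. Identify cocycles $F\to\g$ with elements of $\g^r$. After subdividing $Y$, we can fix $m$ vectors in $\g^r$ that give a basis of $H^1(F,\g)$ for every $x\in Y$. These cocycles define homomorphisms
$$\lambda_x:F\to N_1=\g^m\rtimes G.$$
Their images are dense. Otherwise Lemma \ref{levi} and Schur's lemma would make a nontrivial combination of the cocycles a coboundary.

Apply Construction \ref{switch} to each word, with $\cN=F$. Choose $\Sigma$ so that its squares generate the kernel of $F\to(\Z/2)^r$, whose image in $N_1$ is still dense. Let $\gamma_t(x)\in N=N_1^s$ be the tuple of the $s$ elements $\lambda_x(\Theta_t)$. Grouping one step from each word at a time, Lemma \ref{perfect} shows that $\gamma_t(x)$ is $(1-c)^{\lfloor n^{4/5}\rfloor}$-diffuse, uniformly in $x\in Y$.

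Let $v_1,\dots,v_s$ be the final factors given by the construction. Let $Z$ be the closure of the set of $(x,z)\in Y\times N$ such that every $z_t\lambda_x(v_t)$ lies in $\g^m$, and the resulting $sd\times m$ matrix has rank less than $sd$. These conditions have codimension
$$sd+\max\{0,\ m-sd+1\}\ge m+1$$
in $N$. So $\dim Z<\dim N$, and $\deg Z=n^{O(1)}$. When $z=\gamma_1(x)\cdots\gamma_T(x)$, the matrix is the differential of the word map on the $m$ chosen vectors. Thus a solution $x\in Y$ at which the word map is not a submersion gives a point of $Z$. By Theorem \ref{trans}, this event is negligible.
\end{proof}

\end{document}
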